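\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\M}{\mathcal M}
\newcommand{\OO}{\mathcal O}
\newcommand{\RR}{\mathcal R}
\newcommand{\w}{\omega}

\begin{document}
\title{Algebraicity of symplectic rational $G$-surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every symplectic action of a finite group on a rational surface is equivariantly deformation equivalent to a holomorphic action preserving a K\"ahler form. If the invariant lattice has rank one, the given form is itself K\"ahler for an invariant Del Pezzo structure. An example shows that in general the deformation cannot be omitted. In particular, the groups which occur are exactly the finite subgroups of the plane Cremona group, and every finite symplectic action on $\CP^2$ is linear. The main step is to show that a symplectic curve $D$ in a rational surface with $(2K+D)\cdot[\omega]<0$ deforms equisingularly to an algebraic curve.
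\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the relation between symplectic and algebraic actions of a finite group $G$ on a rational surface. Following Chen, Li and Wu \cite{CLW}, a {\bf symplectic rational $G$-surface} is a symplectic $4$-manifold $(X,\w)$, diffeomorphic to $S^2\times S^2$ or $\CP^2\#N\overline{\CP^2}$, with an effective symplectic action of $G$. A complex rational $G$-surface with an invariant K\"ahler form is an example. These examples account for the finite subgroups of the plane Cremona group \cite{DI}.

The action is {\it minimal} if there is no invariant union of disjoint symplectic $(-1)$-spheres. The main theorem of \cite{CLW} (Theorem 1.3 there) gives two alternatives for a minimal action with $N\ge2$. Either the invariant lattice $H^2(X)^G$ has rank $1$ and $\w$ is monotone, or it has rank $2$ and $X$ is a symplectic $G$-conic bundle. The latter is an invariant genus zero Lefschetz fibration whose fibers are holomorphic for an invariant compatible almost complex structure.

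This parallels the algebraic dichotomy, but leaves open whether there are non-algebraic actions, or even new groups. For instance, in the rank $1$ case with $6\le N\le8$, the conclusion of \cite{CLW} is that $G$ embeds in the Weyl group of $E_N$ without nonzero invariant vectors. The classification of the actions themselves is posed there as the fundamental problem. Earlier results on it concern cyclic and metacyclic groups acting on $\CP^2$ and on Hirzebruch surfaces; see \cite{C1,C2}. We show that, for every finite group and every rational surface, there are no non-algebraic actions.

\subsection{The setup}
An almost complex structure $J$ on a closed connected $4$-manifold is {\it tamed} if some symplectic form tames it. Its canonical class is denoted by $K$. A {\it curve} is a finite union of closed irreducible $J$-holomorphic curves, and a {\it cycle} is a positive integral combination of irreducible curves. A {\it $(-n)$-curve} is an embedded $J$-holomorphic sphere of square $-n$. We identify homology with cohomology, and use the same letter for a curve or closed form and for its class. A real class is {\it nef} if it is nonnegative on all curves.

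\subsection{The symplectic structures}
Our main theorem requires no minimality assumption.

\begin{theorem}\label{t:main}
Let $((X,\w),G)$ be a symplectic rational $G$-surface.
\begin{enumerate}[(1)]
\item There is a $G$-invariant complex structure $I$ on $X$ such that $(X,I)$ is a rational surface and $\w$ is joined to an $I$-K\"ahler form by a path of $G$-invariant symplectic forms.
\item If $H^2(X)^G$ has rank $1$, then $I$ can be chosen so that $\w$ itself is K\"ahler, and $(X,I)$ is a Del Pezzo surface.
\end{enumerate}
\end{theorem}

The path in (1) is necessary in general.

\begin{theorem}\label{t:sharp}
There is a symplectic form $\w$ on $\CP^2\#12\overline{\CP^2}$, invariant under an action of $\Z_3$, which is not K\"ahler for any invariant complex structure.
\end{theorem}

\begin{remark}
The example is an equivariant, rational relative of the non-K\"ahler forms found by Cascini and Panov \cite{CP} on the blow-up of $T^2\times S^2$. It is not minimal. We do not decide whether the path is needed for minimal conic bundles.
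\end{remark}

\subsection{The groups and their actions}

\begin{corollary}\label{c:groups}\hfill
\begin{enumerate}[(1)]
\item A smooth finite group action on a rational surface preserves a symplectic form if and only if it preserves a complex structure. In particular, the finite groups of symplectomorphisms of rational surfaces are, up to isomorphism, the finite subgroups of the plane Cremona group.
\item Every finite subgroup of $\mathrm{Symp}(\CP^2,\w_{FS})$ is conjugate in this group to a subgroup of $PU(3)$.
\end{enumerate}
\end{corollary}

Thus the possible representations on $H^2(X)$ and the possible fixed-point data are the algebraic ones. For example, by \cite{DI}, in the rank $1$ case with $N=6,7,8$ the largest order of $G$ is $648$, $336$, $144$ respectively.

\subsection{Curves in rational surfaces}
We deduce Theorem \ref{t:main} from a statement without a group, applied to a resolution of $X/G$.

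\begin{definition}
A {\bf tame pair} $(V,D)$ is a closed connected $4$-manifold $V$ with a tamed $J$ and a possibly empty curve $D$ near which $J$ is integrable. A {\it deformation} is a smooth family $(V,J_t,D_t)$, $t\in[0,1]$, of tame pairs such that
\begin{itemize}
\item $J_t$ is integrable on the slices of a neighborhood of $\bigcup_t\{t\}\times D_t$;
\item the family is equisingular: after finitely many blow-ups along smooth paths of points, the total transforms of the $D_t$ form an isotopy of simple normal crossing curves.
\end{itemize}
A tame pair is {\bf algebraic} if it deforms to one with $J$ integrable on all of $V$.
\end{definition}

\begin{theorem}\label{t:pairs}
Let $(V,D)$ be a tame pair with $b_1(V)=0$. If $(2K+D)\cdot\w<0$ for some taming form $\w$, then $(V,D)$ is algebraic.
\end{theorem}

\begin{remark}
(a) The closest earlier result is due to Li and Ning \cite{LN}: a connected normal crossing symplectic divisor with $(K+D)\cdot\w<0$ is deformation equivalent to a K\"ahler one. Certain disconnected divisors are treated in \cite{LN2}. The weaker inequality, and the absence of a connectedness assumption, are what we need for quotients. In $\CP^2$, Theorem \ref{t:pairs} covers curves of degree at most $5$ with arbitrary singularities. For rational cuspidal curves see \cite{GS}, and for smooth and nodal curves see \cite{ST,LLS}.

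(b) Several ideas in the proof come from the theory of open algebraic surfaces. We use the minimal model program for $K+\frac12D$ as in Palka \cite{Pa}, the height of a ruling as in Palka--Pe\l ka \cite{PP}, and the extraction of a curve of largest coefficient as in Keel--McKernan \cite{KMc}. Fibered almost complex structures are used as in Siebert--Tian \cite{ST}. Lemma \ref{l:period} is related to the theorem of Moishezon and Livn\'e \cite{Mo}, and its proof uses Stallings' binding ties, in the spirit of Edmonds \cite{Ed}.
\end{remark}

The paper is organized as follows. Section 2 contains preliminary lemmas on tame pairs. In Section 3 we treat pairs with a ruling whose fibers meet $D$ at most four times. Section 4 proves Theorem \ref{t:pairs} by reducing to such rulings, to smooth plane quintics, and to two exceptional kinds of pairs. Theorems \ref{t:main} and \ref{t:sharp} are proved in Section 5.

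\section{Preliminary lemmas on tame pairs}

\subsection{Existence of curves}
A symplectic $4$-manifold with $b_1=0$ and $K\cdot\w<0$ is rational \cite{Liu,OO}. Let $V$ be rational and let $\w$ tame $J$. We use positivity of intersections, Gromov compactness, and the following standard facts.
\begin{enumerate}[(F1)]
\item An irreducible curve has $C^2+K\cdot C\ge-2$, with equality exactly for embedded spheres. Two classes of nonnegative square and positive area have nonnegative product, which vanishes only if they are proportional and of square zero (the light cone lemma).
\item A nonzero integral class $A$ with $A^2-K\cdot A\ge0$ and $(K-A)\cdot\w<0$ is represented by a cycle. If $A^2-K\cdot A\ge2$, the cycle can be chosen through any given point \cite{Ta,LL}.
\item If a class of square zero is represented by an embedded $J$-sphere and by no reducible cycle, its curves are the fibers of a smooth $S^2$-bundle $V\to S^2$ \cite{Gr,Mc}.
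\item An embedded irreducible curve with $K\cdot C<0$ is Fredholm regular \cite{HLS}.
\end{enumerate}
A {\it ruling} is the class $F$ of an embedded $J$-sphere of square zero.

\begin{lemma}\label{l:ruling}
A nef real class $Z$ with $Z^2=0$, $Z\cdot\w>0$ and $K\cdot Z<0$ is a multiple of a ruling.
\end{lemma}

\begin{proof}
Let $U$ be the smallest rational subspace containing $Z$. Suppose that $u\cdot Z<0$ for some $u\in U$, and scale $u$ so that $2u\cdot Z>K\cdot Z$. By Kronecker's theorem there are integral classes $A=\lambda Z+u'$ with $\lambda$ arbitrarily large and $u'$ arbitrarily close to $u$. Then
$$A^2-K\cdot A=\lambda(2u'\cdot Z-K\cdot Z)+O(1)>0,$$
so (F2) represents $A$ by a cycle. This contradicts $A\cdot Z<0$. Hence $U\subset Z^\perp$. The line $\R Z$ is then the radical of $U$, so it is rational.

Let $F$ be the primitive integral positive multiple of $Z$. There are only countably many irreducible curves of negative square, so we can choose a point on none of them. By (F2), a cycle in class $F$ passes through it. A component $C$ through the point has $C^2\ge0$ and $C\cdot F=0$. By (F1), $C$ has class $F$ and is an embedded sphere.
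\end{proof}

\subsection{Straightening}

\begin{lemma}\label{l:straight}
Let $J$ be integrable near a closed set $Z$. Let $C$ be a point, or a curve such that $C\cap Z$ is finite and contains the singular points of $C$. There is an arbitrarily $C^0$-small homotopy of $J$, constant near $Z$ and along $C$, which makes $J$ integrable near $Z\cup C$. This also holds equivariantly for a finite group, and in one-parameter families, relative to endpoints at which the conclusion already holds.
\end{lemma}

\begin{proof}
For a point, take a chart whose differential is complex linear at that point. For a curve, let $\nu$ be the complex normal bundle of its smooth part. Over small punctured discs around the points of $C\cap Z$, choose holomorphic tubular neighborhoods. Extend the holomorphic structure on $\nu$ from these discs to the whole smooth part. Extend the tubular neighborhood so that its differential is complex linear along $C$. We obtain an integrable $J'$ near $C$, equal to $J$ along $C$ and near $C\cap Z$. Interpolating between $J$ and $J'$ in a thin neighborhood of $C$ gives the homotopy.

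These choices can be made equivariantly and with parameters. Any other integrable germ which equals $J$ along $C$ and near $C\cap Z$ is joined to one of the form $J'$, through such germs, by rescaling the normal direction. This gives the relative statement.
\end{proof}

We call this {\it straightening along $C$}. A given taming form remains taming. In particular, to construct a deformation it suffices to have $J_t$ integrable near the singular points of $D_t$.

\subsection{Taming classes and blow-ups}
By a {\it positive current} we mean a closed $2$-current which is nonnegative on all $2$-forms that are nonnegative on complex lines. Sullivan \cite[Theorem I.7]{Su} proved that $J$ is tamed if and only if no nonzero positive current is null-homologous. In that case a class contains a taming form if and only if it is positive on all nonzero positive currents. Call a class {\it semi-taming} if it is nonnegative on all positive currents. Such a class is a limit of classes of taming forms.

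Let $\E$ be a set of irreducible curves with negative definite intersection matrix $-M$. Write $A_\E$ for the orthogonal projection of a class $A$ to $\E^\perp$. The entries of $M^{-1}$ are nonnegative. Hence, if $A\cdot R\ge0$ for all $R\in\E$, then $A_\E-A$ is a nonnegative combination of the curves of $\E$.

\begin{lemma}\label{l:tame}
(1) Let $h:V'\to V$ be a surjective pseudoholomorphic map of closed connected almost complex $4$-manifolds. Suppose $h$ is a finite covering outside a finite union $Z\subset V$ of curves and points, and the structures are integrable near $Z$ and $h^{-1}(Z)$. Then $V$ is tamed if and only if $V'$ is. Both $h^*$ and $h_*$ preserve semi-taming classes.

(2) If $\w$ tames $J$, and $J$ is integrable near a negative definite set $\E$, then $\w_\E$ is semi-taming.
\end{lemma}

\begin{proof}
We use basic properties of positive currents on complex surfaces \cite[Chapter III]{De}.

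(1) Positive currents can be pushed forward by $h$. They can also be pulled back, using local plurisubharmonic potentials near $Z$. Both operations induce the usual maps on cohomology, which proves the last assertion. The pullback of a nonzero positive current is nonzero, so $V$ is tamed if $V'$ is. Conversely, suppose $V$ is tamed and $T$ is a null-homologous positive current on $V'$. Then $h_*T=0$. By the support theorem, $T$ is a combination of curves contracted by $h$. These are negative definite, so $T=0$.

(2) Write a positive current as $T=T'+\sum_{R\in\E}t_RR$, where $T'$ is positive and has no mass on $\E$. We claim $T'\cdot R\ge0$. Let $\sigma$ be the defining section of $\OO(R)$. Choose a metric with $|\sigma|=1$ outside a small neighborhood of $R$, and let $\Theta$ be its Chern form. The class $R$ is represented by
$$\Theta+\frac{i}{2\pi}\partial\bar\partial\log(|\sigma|^2+\epsilon)\ \ge\ \frac{\epsilon}{|\sigma|^2+\epsilon}\,\Theta,$$
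and the claim follows as $\epsilon\to0$. Hence $\w_\E\cdot T=\w_\E\cdot T'\ge\w\cdot T'\ge0$.
\end{proof}

\begin{lemma}\label{l:blow}
(1) If $(V,D)$ is algebraic, so is $(V,D_0)$ for any subcurve $D_0\subset D$.

(2) Let $f:V'\to V$ be the blow-up at a point $p$ near which $J$ is integrable. Then $(V,D)$ is algebraic if and only if $(V',f^{-1}(D\cup\{p\}))$ is.
\end{lemma}

\begin{proof}
Part (1) is clear. Given a deformation of $(V,D)$, extend $p$ to a path $p_t$. We let it follow a singular point of $D_t$, stay in the smooth part of $D_t$, or stay off $D_t$, according to the position of $p$. Straighten at $p_t$ and blow up. Conversely, in a deformation of the blown-up pair, the exceptional curves form a smooth family of $(-1)$-curves with complex neighborhoods, and we blow them down. Tamedness is preserved in both directions by Lemma \ref{l:tame}.
\end{proof}

\section{The structure of ruled pairs}

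\subsection{Rulings of small height}
Let $(V,D)$ be a tame pair with $V$ rational, and let $F$ be a ruling. Its {\it height} is $D\cdot F$. We first deform $J$, keeping $D$ fixed, so that $F$ gives a fibration with complex local models.

Straighten along a sphere in class $F$, and keep this sphere holomorphic. A reducible cycle in class $F$ consists of negative curves orthogonal to $F$. One of them is a $(-1)$-curve, since $K\cdot F=-2$. Straighten along it and blow it down. By (F3), finitely many such steps lead to an $S^2$-bundle. Finally, straighten along the finitely many fibers which contain a blown-down point or are not transverse to the image of $D$. This creates no new tangencies, because the old ones already account for all the branching in the Riemann--Hurwitz formula.

We obtain a map $\pi:V\to B=S^2$ and a finite set $S\subset B$ with the following properties. Near $\pi^{-1}(S)$, the structure $J$ is integrable and $\pi$ is holomorphic in suitable coordinates on $B$. Over $B\setminus S$, the fibers are smooth and transverse to $D$. Let $D_h$ be the union of the components of $D$ not contained in fibers.

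A fiber is {\it light} if it is irreducible, is not contained in $D$, and contains no point of multiplicity greater than $2$ of $D$. Otherwise it is {\it heavy}.

\begin{proposition}\label{p:ruled}
The pair $(V,D)$ is algebraic if $D\cdot F\le3$. It is also algebraic if $D\cdot F=4$ and one of the following holds:
\begin{enumerate}[(i)]
\item there is at most one heavy fiber;
\item there are two heavy fibers, one of which is irreducible and contains no singular point of $D_h$;
\item there are two heavy fibers, and $D_h$ has a component of degree $2$ over $B$.
\end{enumerate}
\end{proposition}

\subsection{Period maps}
Let $\rho:\pi_1(B\setminus S)\to PSL_2(\Z)$ be a homomorphism. A {\it period map} is a smooth $\rho$-equivariant map $\tau$ from the universal cover of $B\setminus S$ to the upper half plane $\HH$ which is holomorphic near $S$. The Schwarz lemma excludes hyperbolic local monodromy. So at $s\in S$ there are two possibilities.
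\begin{itemize}
\item The monodromy is conjugate to $\tau\mapsto\tau+n$. Then $n>0$, and in the corresponding coordinate on $\HH$ the function $\exp(2\pi i\tau/n)$ is a local coordinate at $s$. We call $s$ a {\it pole}.
\item The monodromy has finite order $r\le3$, and $\tau$ tends to one of its fixed points. If $r>1$ and the monodromy rotates by $2\pi a/r$ with $0<a<r$, we call $s$ {\it elliptic of type $(r,a)$}.
\end{itemize}

\begin{lemma}\label{l:period}
Suppose a period map has at most two elliptic points, and at most one of type $(3,2)$. Then, for some complex structure on the oriented sphere $B$, there is a holomorphic period map with the same $\rho$.
\end{lemma}

\begin{proof}
If there is no pole, the image of $\rho$ is finite cyclic and a constant map will do. So assume there is a pole. Let $\phi=j\circ\tau:B\to\CP^1$, where $j$ is the modular function. Choose a straight line $\ell\subset\C$ which separates $1728$ from $0$, is transverse to $\phi$, and misses $\phi(S)$. It cuts the orbifold $\HH/PSL_2(\Z)$ into half planes $O_2$ and $O_3$, where $O_r$ has one cone point, of order $r$. A component of $j^{-1}(O_r)$ is a disc bounded by $r$ lifts of $\ell$, which its stabilizer $\Z_r$ permutes cyclically.

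The set $\phi^{-1}(\ell)$ consists of circles and of {\it edges}, that is, arcs ending at poles. It cuts $B$ into planar regions, each mapped to $O_2$ or $O_3$. Since $\phi$ is holomorphic at the poles, an edge, oriented as boundary of a region over $O_r$, runs along $\partial O_r$ from one end to the other in the positive direction. After a homotopy, each edge maps homeomorphically to $\ell$. When we follow the boundary of a region past a pole, the corresponding lift of $\ell$ advances by one step in the cyclic order.

We first remove the circles. If there is one, then by connectedness of $B$ some region has both a circle and an edge in its boundary. Join them by an embedded arc in the region, avoiding $S$. Slide its endpoint along the boundary past several poles, spiraling if necessary, until $\tau$ maps the two ends to the same lift of $\ell$. The image of the arc can now be pushed across this lift. This homotopy of $\tau$ joins the circle to the edge by a band, and so reduces the number of circles.

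Now let $\Omega$ be a region over $O_r$, whose boundary components have $m_1,\dots,m_k\ge1$ edges. Put $m=\sum m_i$, and let $(r,a_i)$ be the types of the elliptic points in $\Omega$. Computing the monodromy in $\Z_r$ gives $\sum a_i\equiv m\pmod r$. By hypothesis $\sum a_i\le r$, and therefore $\sum a_i\le m$.

Choose a rational function $f$ with poles of orders $m_1,\dots,m_k$, zeros of orders $a_i$, and $(m-\sum a_i)/r$ further zeros of order $r$. For large $c$, identify $\{|f|\le c\}$ with $\Omega$, so that the zeros of order $a_i$ go to the elliptic points. Identify the disc of radius $c$ with $O_r\cup\{\infty\}$, so that $0$ goes to the cone point. We can arrange $f=\phi$ on $\partial\Omega$. The function $f^{1/r}$ provides local lifts to $\HH$.

Two such orbifold maps are homotopic relative to the boundary if they induce the same homomorphism $H_1(\Omega\setminus S,\text{edges})\to\Z_r$. Our maps agree along the boundary and on loops around points of $S$. It remains to compare them on $k-1$ arcs joining the first boundary component to the others. Precomposing $f$ with a twist by $1/m_i$ of a turn along the $i$-th boundary component changes the value on the corresponding arc by a generator. So we can make them agree.

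Doing this in every region replaces $\phi$ by an orientation-preserving branched covering which lifts to a $\rho$-equivariant map to $\HH$. Pull back the complex structure of $\CP^1$.
\end{proof}

\subsection{Proof of Proposition \ref{p:ruled}}
Call an almost complex structure {\it fibered} if it agrees with the given complex structure near $\pi^{-1}(S)$ and makes $D$ and the fibers holomorphic, with all orientations unchanged. Away from $\pi^{-1}(S)$ such a structure is block triangular, and holomorphicity of $D$ is an affine condition on the off-diagonal block. So fibered structures form a contractible space.

They are all tamed. Indeed, on the blown-down $S^2$-bundle take a closed form $\alpha$ positive on the fibers and an area form $\beta$ on $B$. Then $\alpha+c\,\pi^*\beta$ is taming for large $c$, and Lemma \ref{l:tame} applies. Thus it suffices to deform the fibration and the curve, equisingularly and with complex models near the special fibers, until there is an integrable fibered structure.

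\medskip
\noindent{\it Step 1: Integrability.}
Give $B$ a complex structure extending the coordinates near $S$. Assume that either $D\cdot F\le3$, or $D\cdot F=4$ and the cross-ratio $\lambda$ of the four points of $D$ in the fibers is holomorphic. Over a small disc in $B\setminus S$, choose a fiberwise conformal trivialization in which the sheets of $D$ are among $0,1,\infty,\lambda$. The product complex structure makes $\pi$ and $D$ holomorphic. Near $\pi^{-1}(S)$ the given structure does so.

In any fiberwise conformal trivialization, these structures are described by $(0,1)$-forms on the base with values in $\mathfrak{sl}_2(\C)$. Every such form defines an integrable structure, as $B$ has complex dimension one. Holomorphicity of $D$ is an affine condition on the form. Hence a partition of unity on $B$ gives an integrable fibered structure. This settles the case $D\cdot F\le3$.

\medskip
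\noindent{\it Step 2: The elliptic points.}
Let $D\cdot F=4$. Suppose a light fiber meets $D$ at $p$ with multiplicity at least $3$. Take a small bidisc around $p$, with coordinates $(t,w)$ and $\pi=t$, in which $D$ is proper over the $t$-disc. Move this piece of $D$ by $(t,w)\mapsto(t+\epsilon w,w)$, and cut off the motion over an outer annulus, where $D$ is transverse to the fibers. The point $p$ has multiplicity at most $2$, and the piece has only finitely many inflectional directions. So for generic small $\epsilon$ it meets all fibers with local multiplicities at most $2$. Do this at all such points and enlarge $S$. The cross-ratio now degenerates at every light fiber not transverse to $D$.

The Teichm\"uller space of a sphere with four unordered points is $\HH$. The mapping class group acts on it through $PSL_2(\Z)$ with kernel $(\Z_2)^2$, and the action lifts to the universal family. Thus $(V,D_h)$ over $B\setminus S$ is recovered from its monodromy and a period map $\tau_0$. Only heavy fibers can give elliptic points.

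Monodromy of order $3$ in $PSL_2(\Z)$ permutes the sheets by a $3$-cycle, which is impossible in case (iii). Suppose it occurs at the irreducible fiber in case (ii). Placing the fourth sheet at infinity, we can write the other three as
$$w^3+a(t)w+b(t)=0,\qquad a(0)=b(0)=0,\quad b'(0)\ne0.$$
The monodromy does not depend on $a$. For $a=t$ the $j$-invariant has a simple zero, so the type is $(3,1)$. Hence Lemma \ref{l:period} applies in all three cases and gives a holomorphic period map $\tau_1$. After an isotopy of $B$ fixing $S$, its complex structure agrees with the given coordinates near $S$.

\medskip
\noindent{\it Step 3: Deforming $\tau_0$ to $\tau_1$.}
Near each $s\in S$, interpolate linearly between $\tau_0$ and $\tau_1$. At a pole use a coordinate on $\HH$ in which the monodromy is a translation. At other points use a disc model in which it is a rotation. Since $\HH$ is contractible, this extends to a path $\tau_u$ of period maps. It defines a path of families over $B\setminus S$, which we must complete over $S$.

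At a pole, $\exp(2\pi i\tau_u/n)$ is a local coordinate depending smoothly on $u$. In this coordinate the family is independent of $u$, and we glue in the original germ of $(V,D)$.

At any other $s$, the monodromy has finite order in the mapping class group. On a cyclic cover of a disc around $s$, the family extends to a holomorphic $\CP^1$-bundle with four disjoint sections. Take the quotient and its minimal resolution, and include the whole fiber over $s$ in the curve. This is equisingular in $u$, since the action can be linearized at its fixed points, with a section through a fixed point as a coordinate axis.

For $u=0$ this model is bimeromorphic to the original one. Indeed, on the cyclic cover, the identification over the punctured disc matches at least three meromorphic sections. By Lemma \ref{l:blow}, it suffices to prove that the modified pair is algebraic. We have deformed it to a pair with holomorphic cross-ratio, so Step 1 completes the proof. \qed

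\section{Reduction of tame pairs}

In this section we prove Theorem \ref{t:pairs}. Put $P=K+\frac12D$. By Lemmas \ref{l:tame} and \ref{l:blow}, we may pass to an embedded resolution, so it suffices to treat curves with no point of multiplicity greater than $2$. Suppose the theorem fails for such a curve. Choose a counterexample $(V,D)$ of this kind with $b_2(V)$ minimal, and then with the fewest components of $D$. Fix a taming form with $P\cdot\w<0$. Note that $V$ is rational, since $K\cdot\w<0$.

\subsection{Mild configurations}
Let $\E$ be a negative definite set of components of $D$ containing no $(-1)$-curve, and let $D'$ be the union of the other components. Then
$$P_\E=K+\tfrac12D'+\sum_{R\in\E}c(R)R,\qquad c(R)\ge0.$$
We call $\E$ {\it mild} if all the coefficients $c(R)$ are less than $\frac12$. In that case $P_\E\cdot\w\le P\cdot\w<0$. The following classification is local and holds for any tame pair; compare \cite{KMc}.

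\begin{lemma}\label{l:mild}
Each connected component of a mild set is one of the following:
\begin{itemize}
\item an ADE configuration of $(-2)$-curves disjoint from $D'$;
\item a {\bf twig}: a chain $R_1,\dots,R_l$ of $(-2)$-curves with $D'\cdot R_1=1$ and $D'\cdot R_i=0$ for $i>1$;
\item a {\bf rod}: a chain $R_1,\dots,R_l$ disjoint from $D'$, where $R_1$ is a $(-3)$-curve and the others are $(-2)$-curves.
\end{itemize}
\end{lemma}

\begin{proof}
The component is the minimal resolution of a log terminal singularity, so it is a normal crossing tree of spheres \cite[Theorem 4.7]{KM}. Put $b_R=-R^2$ and $w_R=b_R-2+\frac12D'\cdot R$. The coefficients solve
$$b_Rc(R)-\sum_{R'\text{ adjacent to }R}c(R')=w_R,$$
and they dominate every subsolution. So no subsolution takes the value $\frac12$.

If all $w_R$ vanish, we have an ADE configuration. If $w_R>0$, then $w_R\ge(b_R-1)/2$. Two such curves would give a subsolution equal to $\frac12$ on the chain joining them and $0$ elsewhere. So there is only one, say $R_1$. Testing $R_1$ alone gives $w_{R_1}<b_{R_1}/2$, so $(b_{R_1},D'\cdot R_1)$ is $(2,1)$ or $(3,0)$.

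If the tree is not a chain starting at $R_1$, follow it from $R_1$ to the first curve with two further neighbors. The function equal to $\frac12$ on this path and $\frac14$ on these two neighbors is a subsolution, a contradiction.
\end{proof}

The coefficients vanish on ADE configurations. Put $\nu=2l+2$ for a twig and $\nu=2l+1$ for a rod. In both cases
\begin{equation}\label{e:coef}
c(R_i)=(l+1-i)/\nu.
\end{equation}
Let $q_\E(R)$ be the diagonal entry of $M^{-1}$ at $R$, where $-M$ is the intersection matrix of $\E$. On a chain of $(-2)$-curves and on a rod, respectively,
$$q_\E(R_i)=\frac{i(l+1-i)}{l+1},\qquad q_\E(R_i)=\frac{(2i-1)(l+1-i)}{2l+1}.$$
In types $D$ and $E$ we have $q_\E\ge1$, and $q_\E\ge2$ at the branch vertex. If $A\cdot R\ge0$ for all $R\in\E$, then
\begin{equation}\label{e:square}
A_\E^2\ge A^2+\sum_{R\in\E}(A\cdot R)^2q_\E(R),
\end{equation}
with equality if $A$ meets at most one curve in each connected component.

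\begin{lemma}\label{l:reduce}
Let $\F$ be mild, and let $\Sigma$ be a $(-1)$-curve with $\Sigma_\F^2<0$. Then $P_\F\cdot\Sigma\ge0$, and the inequality is strict if $\Sigma\not\subset D$.
\end{lemma}

\begin{proof}
Suppose not. Straighten along $\Sigma$ if $\Sigma\not\subset D$, and put $\G=\F\cup\{\Sigma\}$. Then $P_\G=P_\F-a\Sigma_\F$ with $a\ge0$, and $a>0$ if $\Sigma\subset D$. Hence $P_\G=K+\Delta$, where $\Delta\le\frac12D$ and every curve of $\G$ has coefficient less than $\frac12$ in $\Delta$.

Let $f:V\to V_1$ contract $\Sigma$, and then successively all $(-1)$-curves in the image of $\G$. Put $D_1=f_*D$. Since $K+\Delta=f^*(K_{V_1}+f_*\Delta)$, the surviving curves of $\G$ form a mild set for $(V_1,D_1)$. By Lemma \ref{l:mild}, $D_1$ has normal crossings along them. Consider any other point blown up by $f$, and let $\mu$ be its multiplicity on $D_1$. The first exceptional curve over it has coefficient $\mu/2-1<\frac12$, so $\mu\le2$. Thus $D_1$ has at most double points.

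By Lemma \ref{l:tame}, the class $f_*\w_\G$ is semi-taming, and
$$(K_{V_1}+\tfrac12D_1)\cdot f_*\w_\G=P_\G\cdot\w\le P\cdot\w<0.$$
By minimality $(V_1,D_1)$ is algebraic. Then so is $(V,D)$ by Lemma \ref{l:blow}, a contradiction.
\end{proof}

\subsection{Reduction to rank one}
From now on $\E$ is a maximal mild set. We write $\bar A=A_\E$ and $q=q_\E$.

\begin{lemma}\label{l:rankone}
The space $\E^\perp$ has rank $1$, and $\E$ is nonempty.
\end{lemma}

\begin{proof}
Suppose the rank is at least $2$. Perturb $\w$ so that $\bar\w$ is not proportional to $\bar P$. The class $\bar\w$ has positive square and is positive on all irreducible curves outside $\E$. Since $\bar P\cdot\w<0$, there is a first $t>0$ for which $Z=\bar\w+t\bar P$ has square zero. Then $Z\cdot\w>0$ and $P\cdot Z<0$.

If $Z$ is nef, Lemma \ref{l:ruling} gives a ruling with $P\cdot F<0$, that is, of height at most $3$. This contradicts Proposition \ref{p:ruled}. So $Z\cdot\Sigma<0$ for some irreducible curve $\Sigma\notin\E$. Then $\bar P\cdot\Sigma<0$, and $\bar\Sigma^2<0$ by the light cone lemma. By Lemma \ref{l:reduce}, $\Sigma$ is not a $(-1)$-curve. Hence $K\cdot\Sigma\ge0$, which forces $\Sigma\subset D'$. But then $\E\cup\{\Sigma\}$ is mild, contradicting maximality.

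If $\E$ is empty, then $V=\CP^2$ and $\deg D\le5$. Here $\w$ is standard up to scale \cite{Gr,Ta}. A smooth symplectic curve of degree at most $17$ is symplectically isotopic to an algebraic one \cite[Theorem C]{ST}, so $D$ is not a smooth quintic. Choose a double point $p$ if $\deg D=5$, and a general point $p$ of $D$ otherwise. If $D$ is empty, straighten at any point $p$.

Blow up $p$ and take the reduced total transform, including the exceptional curve. The lines through $p$ give a ruling of height at most $4$, whose heavy fibers are tangent lines to $D$ at $p$. There are two heavy fibers only if $p$ is the intersection of two lines of a quintic, and then the residual cubic is smooth along both. Proposition \ref{p:ruled} and Lemma \ref{l:blow} give a contradiction.
\end{proof}

The classes $-\bar P$ and $-\bar K$ are now positive multiples of $\bar\w$. So they are positive on every irreducible curve outside $\E$. We have $\bar K=K+\sum c(R)R$, summed over the curves in rods. Put $d=\bar K^2$ and $k=-K\cdot D'=-\bar K\cdot D'$. Since $K^2=9-\#\E$,
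\begin{equation}\label{e:noether}
0<d=9-\#\E+\sum_{\text{rods}}\frac{l}{2l+1}.
\end{equation}
Since $\bar P\cdot\bar K=d-k/2$ is positive,
\begin{equation}\label{e:half}
\text{if } D'\ne\emptyset,\text{ then $k$ is a positive integer and } d>\tfrac12.
\end{equation}
Also $D'$ is irreducible if $k=1$. As $\E^\perp$ has rank $1$, any class $A$ with $\bar A\ne0$ gives
\begin{equation}\label{e:dk}
d=\frac{(\bar K\cdot A)^2}{\bar A^2},\qquad k=\frac{(-\bar K\cdot A)(\bar A\cdot D')}{\bar A^2}.
\end{equation}

Let $e$ be the largest coefficient $c(R)$. Choose $E\in\E$ as follows.
\begin{itemize}
\item If $e>0$, take $c(E)=e$, with $E$ in a rod if possible. Then $E$ is the curve $R_1$ of a twig or rod. The symbols $R_i,l,\nu$ will refer to this chain. We have $q(E)=2e$ for a twig and $q(E)=e$ for a rod.
\item If $e=0$, take a branch vertex, or an interior curve of a chain of length at least $4$, if there is one. Then $q(E)>1$. Otherwise all components are of type $A_1,A_2,A_3$, and we take an end of a chain.
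\end{itemize}
The set $\F=\E\setminus\{E\}$ is mild, since the rest of the component of $E$ splits into twigs.

Choose $t>0$ so that $Z=-\bar P-tE_\F$ has square zero. Then $Z\cdot\w>0$, $Z\cdot E>0$ and $\bar P\cdot Z<0$. If $Z$ is nef, Lemma \ref{l:ruling} applies. Otherwise $Z$ is negative on an irreducible curve $\Sigma\notin\E$, which has $\Sigma_\F^2<0$ and $K\cdot\Sigma\le\bar K\cdot\Sigma<0$. So there are two possibilities:
\begin{itemize}
\item Case A: there is a ruling $F$ orthogonal to $\F$;
\item Case B: there is a $(-1)$-curve $\Sigma$ with $\Sigma_\F^2<0$.
\end{itemize}

\subsection{Case A: a ruling}

\begin{lemma}\label{l:A}
Case A does not occur.
\end{lemma}

\begin{proof}
Put $n=F\cdot E\ge1$ and $m=F\cdot D'$. Then $\bar F^2=n^2q(E)$, and $\bar P\cdot F<0$ reads $m+2en<4$. By Proposition \ref{p:ruled}, the height $m+n$ is at least $4$.

We claim $n\le2$. If there are no rods, then $d$ is an integer and $n^2q(E)=4/d\le4$, which suffices as $q(E)\ge\frac12$. Suppose there is a rod and $n\ge3$. Then $e\ge\frac13$ and $m\le1$. If $E$ lies in a twig, then $e>\frac13$ by our choice, and
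$$k=\frac{m}{en^2}+\frac2n<1,$$
contradicting \eqref{e:half}. If $E$ lies in a rod, then $k=m(2-en)/(en^2)<1$, so $m=0$. Hence either $n=4$ and $d=1/(4l\nu)$, or $n=5$, $e=\frac13$ and $d=1/75$. By \eqref{e:noether}, the denominator of $d$ is odd, and it divides $3$ when $e=\frac13$. This proves the claim.

Form the fibration of Section 3.1. Since $\#\F=b_2(V)-2$, each reducible fiber has exactly one component outside $\F$. It is a $(-1)$-curve. As $K\cdot F=-2$, its multiplicity is at least $2$, and is exactly $2$ if $e=0$.

If $e>0$, then $e\ge\frac14$, so $m+n=4$. Let $e=0$. A reducible fiber forces $m$ to be even. So if $m=3$, then $\F=\emptyset$, $d=8$ and $n=1$. Otherwise $m=n=2$ and $q(E)\le1$. In all cases, therefore, $m+n=4$ and $E$ is an end of a chain. Its intersection number with $D'$ is at most $1$, and so is its intersection number with the union of $\F$.

If $n=1$, the section $E$ meets each reducible fiber on a curve of $\F$, so there is at most one reducible fiber. At most one irreducible fiber lies in $D'$, and $D_h$ is smooth along it because $D$ has only double points. So (i) or (ii) of Proposition \ref{p:ruled} holds.

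If $n=2$, no irreducible fiber lies in $D'$. The sphere $E$ meets each reducible fiber in a single point, which is one of the two branch points of $E\to B$. So (i) or (iii) holds. In both cases $(V,D)$ is algebraic, a contradiction.
\end{proof}

\subsection{Case B: a contraction}

\begin{lemma}\label{l:B}
In Case B, one of the following holds.
\begin{enumerate}[(S1)]
\item $K^2=1$, all components of $\E$ are of type $A_1$, $A_2$ or $A_3$, and $D'$ is an irreducible curve in class $-K$.
\item $e=\frac13$, and $\Sigma$ meets $D$ in exactly three points, transversely. They lie on two rods $E,R'$ of length one and on a twig $R''$ of length one.
\end{enumerate}
\end{lemma}

\begin{proof}
Put
$$x=\Sigma\cdot E,\qquad y=\Sigma\cdot D',\qquad s=1+\bar P\cdot\Sigma,\qquad s^+=1+P_\F\cdot\Sigma.$$
Then $s<1$. Since $\Sigma_\F^2<0<\bar\Sigma^2$, the curve $\Sigma$ meets the connected component of $\E$ containing $E$. Also $0<-\bar K\cdot\Sigma\le1$, so $d\le1/\bar\Sigma^2$.

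Apply \eqref{e:square} to $\F$. We have $q_\F\ge\frac12$ on $(-2)$-curves and $q_\F\ge\frac13$ on $(-3)$-curves. The listed values of $q_\F$ give the following.
\begin{itemize}
\item[$(*)$] $\Sigma$ meets $\F$ at most twice, counted with multiplicity. If it does so twice, it meets two distinct curves $R',R''$, where $R'$ is a $(-3)$-curve. The curve $R''$ is a $(-3)$-curve, or a $(-2)$-curve isolated in $\F$, or the $(-2)$-curve of a rod of length two. In the last case $R'$ is a rod of length one.
\end{itemize}

Suppose first that $\Sigma\subset D'$. Then $\Sigma$ meets $\E$ only in first curves of twigs. It meets $E$ once, and by $\bar\Sigma^2>0$ and $(*)$ it meets exactly one other twig. If $\gamma$ is the coefficient there, then $s=y/2+e+\gamma$ with $e,\gamma\ge\frac14$. So $y\le0$ and $s^+=y/2+\frac12+\gamma<1$, contradicting Lemma \ref{l:reduce}. Hence $\Sigma\not\subset D$, and
$$s<1<s^+.$$

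\medskip
\noindent{\it i) $e=0$.}
Here $y\le1$. Let $\theta$ be the highest root of the component of $E$. Let $\epsilon\le1$ be the intersection number of $\Sigma$ with the other curves of that component. The inequality $s^+>1$ gives $x+y+\epsilon\ge3$, so $\Sigma\cdot\theta\ge x+\epsilon\ge2$. On the other hand,
$$1\ge\frac1d=\bar\Sigma^2\ge-1+\frac{(\Sigma\cdot\theta)^2}{2}.$$
Thus $d=y=1$, $x+\epsilon=2$, and $\Sigma\cdot R=-\theta\cdot R$ for all $R\in\E$. In types $D$ and $E$ the numbers $-\theta\cdot R$ sum to $1$, and in type $A$ they vanish except at the ends. Since $x\ge1$, the curve $E$ is an end of a chain. By its choice, all components are of type $A_1,A_2,A_3$. Finally $D'\in\E^\perp$ and $D'\cdot\Sigma=1$, so $D'=-K$. This is (S1).

\medskip
\noindent{\it ii) $e>0$, and $\Sigma$ meets some $R_i$ with $i\ge2$.}
Suppose this is its only intersection with $\F$. Then $s^+>1$ gives $x+y\ge2$. Since $s\ge xe+y/2+1/\nu$ and $e+1/\nu\ge\frac12$, we get $y=0$. Then $(2l+1)/\nu\le s<1$, so $E$ lies in a twig. Now $\bar\Sigma^2\ge-1+\frac83+\frac23>2$, contradicting \eqref{e:half}.

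Otherwise, by $(*)$, we have $l=2$ and $\Sigma$ meets a $(-3)$-curve of coefficient $\gamma\ge\frac13$. By its choice $E$ lies in a rod, so $e=\frac25$ and
$$\frac{2x+1}{5}+\frac y2+\gamma<1<\frac{x+y}{2}+\frac14+\gamma.$$
This forces $x=1$, $y=0$ and $\gamma=\frac13$. Then $\bar\Sigma^2=-1+\frac75+\frac13=\frac{11}{15}$ and $-\bar K\cdot\Sigma=\frac1{15}$, so $d=\frac1{165}$. But $15d$ is an integer by \eqref{e:noether}.

\medskip
In the remaining cases $e>0$, $x\ge1$, and $\Sigma$ misses $R_2,\dots,R_l$. With $\gamma=\sum_{R\in\F}c(R)\,\Sigma\cdot R$, our inequalities are
\begin{equation}\label{e:ineq}
xe+\frac y2+\gamma<1<\frac{x+y}{2}+\gamma.
\end{equation}
By \eqref{e:coef} and the maximality of $e$, every nonzero coefficient is at least $\frac12-e$. If $y\ge1$, the left inequality therefore forces $x=y=1$ and $\gamma=0$, violating the right one. So $y=0$.

\medskip
\noindent{\it iii) $x\ge2$.}
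If $x=2$, then $\gamma>0$. If $e=\frac14$, there are no rods and $\bar\Sigma^2>1$, which is impossible as $d$ is an integer. So $e\ge\frac13$ and $x=2$.

If $E$ lies in a twig, then $\bar\Sigma^2\ge-1+\frac83+\frac13=2$, contradicting \eqref{e:half}. If $E$ lies in a rod, then $0<\gamma<1/\nu$. Coefficients on rods are at least $1/\nu$, so $\Sigma$ meets a twig and $D'\ne\emptyset$. But $-\bar K\cdot\Sigma\le\frac13$ and $\bar\Sigma^2\ge\frac13$, so $d\le\frac13$. This again contradicts \eqref{e:half}.

\medskip
\noindent{\it iv) $x=1$.}
Now $\frac12<\gamma<1-e$. So $\Sigma$ meets two curves $R',R''$ as in $(*)$, both with positive coefficient. Since $e\ge c(R')\ge\frac13$, the curve $R''$ is not a $(-3)$-curve. It is either a twig of length one, with $c(R'')=\frac14$, or the $(-2)$-curve of a rod of length two, with $c(R'')=\frac15$. In both cases $c(R')=\frac13$: in the first because $2c(R')\le e+c(R')<\frac34$, and in the second by $(*)$.

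Suppose $c(R'')=\frac15$. Then $\frac25\le e<\frac7{15}$. If $E$ lies in a twig, then $d=(\frac7{15})^2/(2e-\frac1{15})<\frac12$, which is impossible. If $E$ lies in a rod, then $2\le l\le6$, and
$$d=\frac{(\frac7{15}-e)^2}{e-\frac1{15}}=\frac1{75},\ \frac8{1995},\ \frac1{765},\ \frac1{2640},\ \frac1{15015}$$
respectively. By \eqref{e:noether}, the denominator divides $\mathrm{lcm}(3,5,\dots,2l+1)$. This leaves $l=6$. There the factor $11$ requires a rod of length $5$, and rods of lengths $5$ and $6$ make the right side of \eqref{e:noether} negative.

So $c(R'')=\frac14$ and $\frac13\le e<\frac5{12}$. If $E$ lies in a twig, then $l=3$ or $4$, and
$$k=\frac23\cdot\frac{2e+\frac12}{2e-\frac16}=\frac{10}{7}\ \text{ or }\ \frac{26}{19}.$$
If $E$ lies in a rod, then $l=1$ or $2$, and $k=\frac12(\frac23-e)/(e-\frac16)$ equals $1$ or $\frac47$. As $k$ is an integer, $E$ is a rod of length one. This is (S2).
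\end{proof}

\subsection{The exceptional pairs; proof of Theorem \ref{t:pairs}}
In both (S1) and (S2), the curve $D'$ is irreducible with $K\cdot D'=-1$. The pair $(V,\E)$ has fewer components than $(V,D)$, so it is algebraic. We shall carry $D'$ along a deformation of it, which will give the final contradiction.

\begin{lemma}\label{l:persist}
Consider a deformation of a tame pair on a rational surface. Suppose its curve contains a negative definite set $\G$, without $(-1)$-curves, such that $\G^\perp$ has rank $1$ and $K_\G\cdot\w<0$. Let $A$ be an integral class with $A^2=K\cdot A=-1$ and $A\cdot R\ge0$ for all $R\in\G$. Suppose $-K_\G\cdot A$ is the least positive value of $K_\G$ on integral classes. Then $A$ is represented by a smooth family of $(-1)$-curves along the deformation.
\end{lemma}

\begin{proof}
For each $t$, the class $-K_\G$ is semi-taming by Lemma \ref{l:tame}. Applying (F2) with a nearby taming class, we represent $A$ by a cycle. It has the form $A'+Y$, where $A'$ is irreducible and $Y\ge0$ is supported on $\G$. Then
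$$A'^2+K\cdot A'=-2-2A\cdot Y+Y^2-K\cdot Y.$$
By (F1), $Y=0$ and $A'$ is an embedded sphere. It is unique, and varies smoothly by (F4).
\end{proof}

We first put (S1) and (S2) in a common form. In (S2) we have $\bar\Sigma^2=\frac16$, $-\bar K=2\bar\Sigma$ and $\overline{D'}=3\bar\Sigma$. With $Z=2\Sigma+E+R'+R''$, it follows that $K+Z=-\frac13\sum R$, summed over the rods other than $E,R'$. Since $(K+Z)\cdot Z=0$, this class is zero or represented by a cycle, by (F2). Hence there are no other rods.

Lemma \ref{l:persist} applies to $\Sigma$ and $\E$, as $-\bar K\cdot\Sigma=\frac13$. The resulting spheres meet each connected component of $\E$ at most once, so the family is equisingular. Thus $(V,\E\cup\Sigma)$ is algebraic.

In (S2), let $W$ be the blow-down of $\Sigma$. The curves $E,R'$ become an $A_2$ configuration, and $R''$ becomes a $(-1)$-curve $L$ through its node. In (S1), put $W=V$. In both cases let $D_0$ and $C$ be the images of $\E$ and $D'$. Then $K_W^2=1$, the pair $(W,D_0)$ is algebraic, and $D_0$ contains a negative definite set $\RR$ of eight $(-2)$-curves. We have $D_0=\RR$ in (S1) and $D_0=\RR\cup L$ in (S2). By Lemma \ref{l:blow}, it suffices to prove that $(W,D_0\cup C)$ is algebraic. Fix a deformation $J_t$ of $(W,D_0)$ with $J_1$ integrable.

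In (S2), we have $C^2=\frac32-\sum_{\text{twigs}}\frac{l}{l+1}\le1$, so $C^2=\pm1$ by adjunction. If $C^2=-1$, then $C$ persists by Lemma \ref{l:persist}, applied to $\RR$. It meets each connected component of $D_0$ at most once, and we are done. If $C^2=1$, then $R''$ is the only twig and $C$ is disjoint from $\RR$. So in both cases we may assume that $C$ has class $-K_W$.

\begin{lemma}\label{l:smooth}
For every $t$, every irreducible $J_t$-curve in class $-K_W$ is an embedded torus.
\end{lemma}

\begin{proof}
Otherwise, by adjunction, there is a sphere $Q$ in this class with one node or one cusp. It is disjoint from $\RR$. Let $Y$ be obtained from $W$ by collapsing each connected component of $\RR$. Using $J_1$, we see that $Y$ is homeomorphic to a Del Pezzo surface with rational double points. A connected finite cover of $W\setminus\RR$ completes to another such surface $\tilde Y$, so $b_1(\tilde Y)=0$ and $b_2^+(\tilde Y)=1$. In particular, the preimage of an irreducible curve of positive square in $Y$ is connected.

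It follows that the cyclic group $H_1(Q)$ surjects onto $H_1(W\setminus\RR)$. The latter is dual to $\Lambda=K_W^\perp/\langle\RR\rangle$, where $K_W^\perp$ is the unimodular lattice $E_8$. So $\Lambda$ is cyclic. The discriminant group of $\langle\RR\rangle$ is an extension of the dual of $\Lambda$ by $\Lambda$. It has order $|\Lambda|^2$ and is generated by two elements.

In (S1), the types of rank $8$ with square discriminant are $8A_1$, $4A_1+2A_2$, $4A_2$ and $2A_1+2A_3$. Each discriminant group needs at least four generators, a contradiction.

In (S2), $3$ divides $|\Lambda|$, so there is a connected cyclic triple cover $\tilde Y\to Y$. The image of $L$ in $Y$ is a topological sphere of square $1$. Its preimage is connected, so the cover is branched at the $A_2$ point on $L$. It is also branched at another point, since $A_2$ is primitive in $E_8$. Thus $\chi(\tilde Y)\le9-4$ and $b_2(\tilde Y)\le3$.

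The curve $Q$ must be nodal, and its preimage is a triangle $Q_1,Q_2,Q_3$ with $Q_i^2=-1$. The preimage of $L$ consists of three spheres $L_i$ through a common smooth point. They satisfy $L_i\cdot L_j=\mu\ge1$ for $i\ne j$, and $L_i^2=1-2\mu$. Number the curves cyclically so that $Q_i\cdot L_j=\delta_{ij}$. For a primitive cube root of unity $\zeta$, the classes $\sum\zeta^iQ_i$ and $\sum\zeta^iL_i$ have Hermitian intersection matrix
$$3\begin{pmatrix}-2&1\\1&1-3\mu\end{pmatrix},$$
which is nonsingular. So both nontrivial eigenspaces of the deck group on $H_2(\tilde Y;\C)$ have dimension at least $2$. This contradicts $b_2(\tilde Y)\le3$.
\end{proof}

A reducible cycle in class $-K_W$ has the form $A+Y$, where $A$ is irreducible and $Y\ne0$ is supported on $\RR$. Then $K_W\cdot A=-1$ and $A^2=1+Y^2<0$, so $A$ is a $(-1)$-curve. There are finitely many $(-1)$-curves, and they vary in smooth families by Lemma \ref{l:persist}. Straighten along them one at a time, keeping the $J_t$ unchanged near $D_0$, keeping $J_1$ unchanged, and keeping $J_0$ unchanged near $C$. Now $J_t$ is integrable near every reducible cycle in class $-K_W$.

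By (F4), the pairs $(t,C')$, with $C'$ an embedded $J_t$-torus in class $-K_W$, form a $3$-manifold which maps submersively to $[0,1]$. Let $\M$ be the component of $(0,C)$, and let $\M_t$ be its slices. We claim that $\M_1\ne\emptyset$.

If not, the image of $\M$ is an interval $[0,t_0)$. By Gromov compactness and Lemma \ref{l:smooth}, every limit of curves in $\M_t$ as $t\to t_0$ is reducible. So for some $t$ near $t_0$, all curves of $\M_t$ lie in a compact subset of an open set $U\ne W$ on which $J_t$ is integrable.

The set $\M_t$ is open and closed among the smooth compact curves of $U$. Its closure in the Barlet cycle space of $U$ is therefore a union of one-dimensional irreducible components, and it is compact by Bishop's theorem; see \cite{BM}. By the proper mapping theorem, the corresponding cycles sweep out a compact two-dimensional analytic subset of $U$. Its two-dimensional part is open and closed in $W$, which is absurd. This proves the claim.

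Choose a path in $\M$ from $(0,C)$ to $\M_1$. Its curves are disjoint from $\RR$, and in (S2) they meet $L$ once. After straightening along them, we obtain a deformation of $(W,D_0\cup C)$ to an integrable pair. This contradicts the choice of $(V,D)$ and proves Theorem \ref{t:pairs}. \qed

\section{The structure of the actions}

\subsection{Proof of Theorem \ref{t:main}}
We show, by induction on $b_2(X)$, that an invariant $\w$-tame $J$ is joined to an integrable structure by a path of invariant tamed structures. The invariant structures tamed by a fixed invariant form make up a connected space. So we may change $J$ within that space, and we may change the taming form.

\medskip
\noindent{\it Reduction to $K\cdot\w<0$.}
Suppose there is an invariant union of disjoint symplectic $(-1)$-spheres. Choose $J$ so that they are holomorphic and $J$ is integrable near them, and blow them down. The result is tamed by Lemma \ref{l:tame}, and the taming form can be averaged over $G$. By induction it has a path of the required kind. Straighten this path equivariantly at the blown-down points and blow up again.

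So assume that the action is minimal. If $b_2(X)\le2$ or $\w$ is monotone, then $K\cdot\w<0$. Otherwise \cite[Theorem 1.3]{CLW} gives a conic bundle $\pi$ with $J$-holomorphic fibers. For an area form $\beta$ on the base and large $c$, the form $\w+c\,\pi^*\beta$ tames $J$ and is negative on $K$. After averaging it, we may assume $K\cdot\w<0$.

\medskip
\noindent{\it The quotient.}
The set $\Theta$ of points with nontrivial stabilizer is a finite union of points and embedded curves. Take $J$ linear in equivariant Darboux charts at the isolated and singular points of $\Theta$, and straighten equivariantly along its curves. Then $X/G$ is a normal complex surface near $\Theta/G$. Let $V\to X/G$ be a resolution, an isomorphism outside $\Theta/G$, such that the preimage $D$ of $\Theta/G$ is a simple normal crossing curve.

Complete the $G$-covering $X\setminus\Theta\to V\setminus D$ to a normal branched covering of $V$. Let $\hat X$ be its minimal resolution. There are maps
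$$X\xleftarrow{\ p\ }\hat X\xrightarrow{\ h\ }V,$$
where $p$ is a composition of blow-ups at $G$-orbits. In particular $b_1(V)=0$. By Lemma \ref{l:tame}, $(V,D)$ is a tame pair and $H=h_*p^*\w$ is semi-taming.

Let $C_i$ be the irreducible curves of $\Theta$, and let $m_i\ge2$ be the order of the generic stabilizer of $C_i$. The Hurwitz formula gives
$$p_*h^*K_V=K_X-\sum(m_i-1)C_i,\qquad p_*h^*D=\sum m_iC_i.$$
Therefore
$$(2K_V+D)\cdot H=2K_X\cdot\w-\sum(m_i-2)\,C_i\cdot\w<0.$$
By Theorem \ref{t:pairs}, there is a deformation $(V,J_t,D_t)$ with $J_1$ integrable.

\medskip
\noindent{\it Lifting the deformation.}
The isotopy $D_t$ transports the $G$-covering to each $V\setminus D_t$. Near a point of $D_t$ there are holomorphic coordinates, smooth in $t$, in which $D_t$ is a union of axes. In these coordinates the completed covering and its minimal resolution are toric and independent of $t$. So we obtain a smooth family $\hat X_t$ of almost complex $G$-manifolds.

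The exceptional curves of $p$ lie over $D$, and so persist in this family with the same configuration. Blowing them down orbit by orbit gives a smooth family $X_t$ with $X_0=X$ and $X_1$ integrable. Each $X_t$ is tamed by Lemma \ref{l:tame}. Trivializing the family equivariantly gives the required path, and completes the induction.

\medskip
\noindent{\it The symplectic forms.}
Let $I$ be the endpoint of the path. A complex surface diffeomorphic to a rational surface is rational \cite{FQ}, so $I$ has an invariant K\"ahler form. Taming is an open condition, and the invariant forms taming a fixed structure make up a nonempty convex set. A partition of unity in $t$ therefore gives a path $\w_t$ of invariant symplectic forms from the original $\w$ to this K\"ahler form. This proves (1).

If $H^2(X)^G$ has rank $1$, rescale so that the class of $\w_t$ is constant. Moser's argument gives an equivariant diffeomorphism $\phi$ with $\phi^*\w_1=\w$, and $\w$ is K\"ahler for $\phi^*I$. The class $K$ is invariant, hence a multiple of $\w$. The multiple is negative because the surface is rational. This proves (2). \qed

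\begin{proof}[Proof of Corollary \ref{c:groups}]
One implication in (1) is Theorem \ref{t:main}, and the other follows by averaging a K\"ahler form. Every finite subgroup of the Cremona group acts biregularly on a smooth rational surface \cite{DI}, which gives the statement on groups.

For (2), Theorem \ref{t:main} makes $\w_{FS}$ K\"ahler for an invariant complex structure biholomorphic to the standard one. Choose the biholomorphism so that it carries $G$ into $PU(3)$. It carries $\w_{FS}$ to an invariant K\"ahler form cohomologous to $\w_{FS}$. Apply the equivariant Moser argument to the segment between these two forms.
\end{proof}

\subsection{Proof of Theorem \ref{t:sharp}}
Let $T$ be a flat elliptic curve of area $1$, and give $\CP^1$ a round form of large area. Let $X_0$ be the minimal resolution of the quotient of $T\times\CP^1$ by $(x,z)\mapsto(-x,-z)$. It is a rational elliptic surface with $b_2=10$, whose fiber class $f=-K_{X_0}$ is primitive. The group $G=\Z_3$ acts by rotating $z$. Choose an invariant K\"ahler form which equals the product form away from a small neighborhood of the exceptional curves.

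The space $H^0(X_0,-K)$ is spanned by $\partial_x\wedge\partial_z$ and $z^2\partial_x\wedge\partial_z$. The space $H^1(X_0,-K)$ is spanned by $d\bar x\otimes z\,\partial_x\wedge\partial_z$, and $H^2(X_0,-K)=0$. So the equivariant index of the anticanonical bundle is $\chi+\chi^{-1}-1$, where $\chi$ is a nontrivial character of $G$.

The product of $T$ with the sector $0<\arg z<\pi/3$ embeds in $X_0$, and its three translates are disjoint. By a lemma of Polterovich (see \cite{Gu}), every $4$-ball embeds symplectically in the product of $T$ with a sufficiently large disc. So we can blow up a free orbit of three balls of capacity $2$. We obtain an invariant form $\w$ on $X=\CP^2\#12\overline{\CP^2}$ with
$$K=-f+E_1+E_2+E_3,\qquad \w\cdot f=1,\qquad \w\cdot E_i=2,\qquad \w^2>2.$$

Suppose $\w$ is K\"ahler for an invariant complex structure $I$. Then $(X,I)$ is rational, so the pullback $\mathcal L$ of the anticanonical bundle of $X_0$ has an invariant $I$-holomorphic structure. Shrinking the balls shows that $I$ is equivariantly homotopic to the structure of the complex blow-up of $X_0$ at a free orbit. Hence $\mathcal L$ still has index $\chi+\chi^{-1}-1$.

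A rational surface has a nef class which is negative on $K$, and this class is nonnegative on $f$ by the light cone lemma. So $K-f$ is not effective and $H^2(\mathcal L)=0$. It follows that $h^0(\mathcal L)\ge2$.

A moving irreducible component $C$ of $|\mathcal L|$ has $C^2\ge0$ and area at most $1$. The Hodge index theorem gives $(C+f)^2\le4/\w^2<2$. Thus $C\cdot f=0$, and $C$ has class $f$. So $|\mathcal L|$ defines a genus one fibration with fiber class $f$.

Since $K^2=-3$, this fibration is not relatively minimal. Some fiber contains a $(-1)$-curve $\Sigma$, which has area less than $1$. Its class therefore differs from each $E_i$. Distinct exceptional classes have nonnegative intersection, so $K\cdot\Sigma=\sum_iE_i\cdot\Sigma\ge0$. This contradicts $K\cdot\Sigma=-1$. \qed

\begin{thebibliography}{CLW}

\bibitem[BM]{BM} D. Barlet and J. Magn\'usson, {\it Complex analytic cycles I}, Grundlehren Math. Wiss. 356, Springer, 2019.

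\bibitem[CP]{CP} P. Cascini and D. Panov, {\it Symplectic generic complex structures on four-manifolds with $b_+=1$}, J. Symplectic Geom. 10 (2012).

\bibitem[C1]{C1} W. Chen, {\it Group actions on $4$-manifolds: some recent results and open questions}, Proceedings of the G\"okova Geometry-Topology Conference 2009.

\bibitem[C2]{C2} W. Chen, {\it $G$-minimality and invariant negative spheres in $G$-Hirzebruch surfaces}, J. Topol. 8 (2015); arXiv:1312.0848.

\bibitem[CLW]{CLW} W. Chen, T.-J. Li and W. Wu, {\it Symplectic rational $G$-surfaces and equivariant symplectic cones}, J. Differential Geom. 119 (2021); arXiv:1708.07500.

\bibitem[De]{De} J.-P. Demailly, {\it Complex analytic and differential geometry}, online book, 2012.

\bibitem[DI]{DI} I. Dolgachev and V. Iskovskikh, {\it Finite subgroups of the plane Cremona group}, in Algebra, arithmetic, and geometry, Vol. I, Progr. Math. 269, Birkh\"auser, 2009.

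\bibitem[Ed]{Ed} A. Edmonds, {\it Deformation of maps to branched coverings in dimension two}, Ann. of Math. 110 (1979).

\bibitem[FQ]{FQ} R. Friedman and Z. Qin, {\it On complex surfaces diffeomorphic to rational surfaces}, Invent. Math. 120 (1995).

\bibitem[GS]{GS} M. Golla and L. Starkston, {\it The symplectic isotopy problem for rational cuspidal curves}, Compos. Math. 158 (2022); arXiv:1907.06787.

\bibitem[Gr]{Gr} M. Gromov, {\it Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. 82 (1985).

\bibitem[Gu]{Gu} L. Guth, {\it Symplectic embeddings of polydisks}, Invent. Math. 172 (2008).

\bibitem[HLS]{HLS} H. Hofer, V. Lizan and J.-C. Sikorav, {\it On genericity for holomorphic curves in four-dimensional almost-complex manifolds}, J. Geom. Anal. 7 (1997).

\bibitem[KMc]{KMc} S. Keel and J. McKernan, {\it Rational curves on quasi-projective surfaces}, Mem. Amer. Math. Soc. 140 (1999).

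\bibitem[KM]{KM} J. Koll\'ar and S. Mori, {\it Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem[LLS]{LLS} J. Li, Y. Li and H.-Y. Sun, {\it Symplectic isotopy of nodal plane curves and fillings of transverse links}, arXiv:2612.45384.

\bibitem[LL]{LL} T.-J. Li and A.-K. Liu, {\it General wall crossing formula}, Math. Res. Lett. 2 (1995); {\it The equivalence between SW and Gr in the case where $b^+=1$}, Internat. Math. Res. Notices (1999).

\bibitem[LN1]{LN} T.-J. Li and S. Ning, {\it Symplectic log Kodaira dimension $-\infty$, affine-ruledness and unicuspidal rational curves}, arXiv:2501.14668.

\bibitem[LN2]{LN2} T.-J. Li and S. Ning, {\it Symplectic log Kodaira dimension $-\infty$, Hirzebruch--Jung strings and weighted projective planes}, arXiv:2605.09788.

\bibitem[Liu]{Liu} A.-K. Liu, {\it Some new applications of general wall crossing formula, Gompf's conjecture and its applications}, Math. Res. Lett. 3 (1996).

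\bibitem[Mc]{Mc} D. McDuff, {\it The structure of rational and ruled symplectic $4$-manifolds}, J. Amer. Math. Soc. 3 (1990).

\bibitem[Mo]{Mo} B. Moishezon, {\it Complex surfaces and connected sums of complex projective planes}, with an appendix by R. Livn\'e, Lecture Notes in Math. 603, Springer, 1977.

\bibitem[OO]{OO} H. Ohta and K. Ono, {\it Notes on symplectic $4$-manifolds with $b_2^+=1$, II}, Internat. J. Math. 7 (1996).

\bibitem[Pa]{Pa} K. Palka, {\it Cuspidal curves, minimal models and Zaidenberg's finiteness conjecture}, J. Reine Angew. Math. 747 (2019).

\bibitem[PP]{PP} K. Palka and T. Pe\l ka, {\it Classification of del Pezzo surfaces of rank one. I. Height 1 and 2. II. Descendants with elliptic boundaries}, arXiv:2412.21174.

\bibitem[ST]{ST} B. Siebert and G. Tian, {\it On the holomorphicity of genus two Lefschetz fibrations}, Ann. of Math. 161 (2005).

\bibitem[Su]{Su} D. Sullivan, {\it Cycles for the dynamical study of foliated manifolds and complex manifolds}, Invent. Math. 36 (1976).

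\bibitem[Ta]{Ta} C. H. Taubes, {\it Seiberg--Witten and Gromov invariants for symplectic $4$-manifolds}, International Press, 2000.

\end{thebibliography}

\end{document}
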